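\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\M{\mathcal{M}}

\begin{document}

\title{\Large\bf On limit spaces and fundamental groups of manifolds with Bakry-Emery Ricci curvature bounded below and arbitrary potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove two volume comparison estimates in the mean for compact $n$-manifolds with $Ric+\nabla^2f\geq Kg$, with no assumption on the potential $f$. As an application, we show that every measured limit of such manifolds, with bounded diameter or with $K>0$, is rectifiable of a single dimension $k\leq n$. Thus the structure theorems of Cheeger-Colding and Colding-Naber hold for the Bakry-Emery Ricci curvature, although the Bishop-Gromov inequality fails. Moreover, we prove a Margulis lemma. It implies that a compact manifold with almost non-negative Bakry-Emery Ricci curvature has a virtually nilpotent fundamental group.
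\end{abstract}

\section{Introduction}

A basic problem about the Bakry-Emery Ricci curvature $Ric+\nabla^2f$ \cite{BE} is to decide which consequences of a lower Ricci curvature bound remain true for it. For the first eigenvalue the answer is very satisfactory. The estimates of Chen and Wang \cite{CW}, Bakry and Qian \cite{BQ}, Andrews and Ni \cite{AN}, and Futaki, H. Li and X.-D. Li \cite{FLL} involve the curvature bound and the diameter, and nothing about $f$. The situation is different for limit spaces and fundamental groups. Their theory rests on the Bishop-Gromov inequality, which is false in this generality, and it has been extended under additional bounds on $f$ or $\nabla f$ \cite{WW,WZ,ZZ,J}. In this paper we show that, for compact manifolds, such bounds are not needed for the rectifiability of limit spaces, the constancy of their dimension, or the virtual nilpotence of fundamental groups. It is enough to bound the dimension of the manifold.

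We begin with some notation. Manifolds are connected and have no boundary. For $K\in\R$ and $D\in(0,\infty]$, let $\M(n,K,D)$ be the class of compact $n$-dimensional weighted manifolds $(M,g,\mu)$, where $d\mu=e^{-f}dv$ and $f\in C^\infty(M)$, such that
$$
Ric+\nabla^2f\geq Kg,\qquad {\rm diam}(M,g)\leq D,\qquad \mu(M)=1.
$$
The last condition only fixes an additive constant in $f$. {\it The value $D=\infty$ is allowed only when $K>0$.} Thus $\M(n,\lambda,\infty)$ contains all compact shrinking Ricci solitons $Ric+\nabla^2f=\lambda g$ of dimension $n$. We write $L=\Delta-\nabla f\cdot\nabla$ for the Witten-Laplacian, and we measure the volume around $x$ at scale $r$ by
$$
v(x,r)=\int e^{-d(x,y)^2/r^2}d\mu(y).
$$

Our first result compares these volumes at two scales and at two points.

\begin{theorem}\label{th1}
There is a constant $C=C(n,K,D)$ such that, for all $(M,g,\mu)\in\M(n,K,D)$ and all $0<r\leq R$,
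\begin{eqnarray}
\int_M\log\frac{v(x,R)}{v(x,r)}\,d\mu(x)&\leq& n\log\frac Rr+C,\label{bg}\\
\int_M\int_M\left|\log\frac{v(x,r)}{v(y,r)}\right|d\mu(x)d\mu(y)&\leq& C.\label{hom}
\end{eqnarray}
\end{theorem}

We say that $(M_j,g_j,\mu_j)$ {\it converges in the measured sense} to $(X,d,\mu)$ if the $M_j$ embed isometrically in one complete separable metric space, in which $\mu_j$ converges weakly to a probability measure $\mu$ with support $X$. See \cite{Gr,GPW,GMS}. Theorem \ref{th1} leads to our main result.

\begin{theorem}\label{th2}
Every sequence in $\M(n,K,D)$ has a subsequence which converges in the measured sense. For every limit $(X,d,\mu)$ there is an integer $k\in[0,n]$ with the following property. Given $\varepsilon>0$, there are countably many compact sets $A_i\subset X$ which cover $\mu$-almost all of $X$, and $(1+\varepsilon)$-bi-Lipschitz embeddings $\Phi_i:A_i\to\R^k$ such that $(\Phi_i)_*(\mu|_{A_i})$ is absolutely continuous with respect to Lebesgue measure.
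\end{theorem}

In particular, $\mu$ is concentrated on a $k$-rectifiable set and is absolutely continuous with respect to the Hausdorff measure $\mathcal H^k$. No non-collapsing condition is assumed.

The method also works on the universal cover, where it gives the following.

\begin{theorem}\label{th3}
Let $D<\infty$. There is $\varepsilon=\varepsilon(n,K,D)>0$ such that, for all $(M,g,\mu)\in\M(n,K,D)$ and all $p\in M$, the subgroup of $\pi_1(M,p)$ generated by the loops of length at most $\varepsilon$ is virtually nilpotent.
\end{theorem}

\begin{corollary}\label{cor}
There is $\varepsilon(n)>0$ with the following property. Suppose that a compact $n$-manifold $(M,g)$ satisfies
$$
Ric+\nabla^2f\geq-\frac{\varepsilon(n)}{{\rm diam}(M,g)^2}\,g
$$
for some $f\in C^\infty(M)$. Then $\pi_1(M)$ is virtually nilpotent and $b_1(M)\leq n$.
\end{corollary}

\begin{remark}\rm
For constant $f$, the rectifiability of limit spaces is due to Cheeger and Colding \cite{CC}, and the constancy of the dimension to Colding and Naber \cite{CN}. For $RCD(K,N)$ spaces with $N<\infty$, see Mondino-Naber \cite{MN}, Gigli-Pasqualetto \cite{GP} and Bru\`e-Semola \cite{BS}. On a weighted manifold this condition means $Ric+\nabla^2f-\frac{1}{N-n}df\otimes df\geq Kg$. Wang and Zhu \cite{WZ} studied limit spaces when $|\nabla f|$ is uniformly bounded, and Zhang and Zhu \cite{ZZ} allowed certain controlled singularities of $\nabla f$. To our knowledge, neither conclusion was known for arbitrary $f$.

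We do not regard the first sentence of Theorem \ref{th2} as new. A weighted manifold with $Ric+\nabla^2f\geq Kg$ generates a super Ricci flow, and precompactness can be deduced from Bamler's theory \cite{Bam2}. We include the short proof which Theorem \ref{th1} provides.
\end{remark}

\begin{remark}\rm
For constant $f$, the Betti number bound in Corollary \ref{cor} is due to Gromov and Gallot, see \cite{Gr}. The virtual nilpotence was conjectured by Gromov. For its proof and for the Margulis lemma, see Cheeger-Colding \cite{CC0}, Kapovitch-Wilking \cite{KW} and Breuillard-Green-Tao \cite{BGT}. Jaramillo \cite{J} treated the Bakry-Emery case under bounds on the potential. For constant $f$, the paper \cite{KW} also bounds the index of the nilpotent subgroup. Our proof gives such a bound only modulo a finite normal subgroup.
\end{remark}

\begin{remark}\rm
There is no pointwise version of $(\ref{bg})$, and measured convergence cannot be replaced by Gromov-Hausdorff convergence. Let $g_0$ be the round metric on $S^n$, $n\geq3$, let $U>0$, and put $g=U^{2/(n-2)}g_0$ and $f=\log U+{\rm const}$. The conformal change formulas give
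$$
Ric(g)+\nabla_g^2f=\left(n-1-\frac{\Delta_0U}{(n-2)U}\right)g_0+\frac{|df|_0^2\,g_0-df\otimes df}{n-2},
$$
which is positive if $\Delta_0U\leq U$. Take $U=\chi(1+\delta\sum_{i=1}^NG_i)$. Here the $G_i$ are Green functions of $1-\Delta_0$ with distinct poles, and $\chi$ is smooth and concave, equal to the identity on $[0,T]$ and constant on $[T+1,\infty)$. Then $\Delta_0U\leq U$. Near each pole $g$ is a capped cylinder, which is thin for small $\delta$, and whose length can be prescribed by the choice of $T$. We obtain a sphere with $N$ thin hairs of length about one, where $N$ is arbitrary. Hence $\M(n,0,7)$ is not Gromov-Hausdorff precompact, and its measures are not uniformly doubling.
\end{remark}

The dimension enters our proofs in one way only. The reverse Poincar\'e inequality bounds the Fisher information matrix of the heat kernel with respect to its base point, and this matrix has size $n$. This observation has been used for Ricci flows by Bamler \cite{Bam1} and by Chow and Koirala \cite{CK}, and under a lower Ricci bound by Koirala \cite{Ko}. Since our heat kernel is symmetric, it replaces the Li-Yau inequality after averaging over the base point. The estimate $(\ref{hom})$ needs in addition Bochner's formula and the lower bound for the first eigenvalue. It is an analogue, at every scale, of the bound for the variance of the potential of a log-concave measure on $\R^n$ \cite{BM,Ng}.

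\section{Proof of Theorem \ref{th1}}

Some of our estimates will be needed on limit spaces too. We therefore begin with an $RCD(K,\infty)$ space $(X,d,\mu)$ in the sense of \cite{AGS}, where $\mu$ is a probability measure of full support. Every member of $\M(n,K,D)$ is such a space. Let $P_t=e^{tL}$ be the heat semigroup, and put
$$
\kappa(t)=\frac{K}{e^{2Kt}-1},\qquad r_t=\kappa(t)^{-1/2},\qquad \sigma(t)=\int_0^t\sqrt{\kappa(s)}\,ds,
$$
with $\kappa(t)=1/(2t)$ if $K=0$. Then $\sigma(t)^2=2t+O(t^2)$ as $t\to0$, and
\begin{equation}\label{intk}
\int_s^t\kappa=\log\frac{r_t}{r_s}-K(t-s).
\end{equation}
We shall use the following known facts.

\begin{theorem}\label{facts}
(Ambrosio-Gigli-Savar\'e \cite{AGS}, Wang \cite{W}, H.-Q. Li \cite{Li}, Savar\'e \cite{Sa})
The space $X$ is a length space. For $x\in X$ and $t>0$ there is a probability measure $\nu_{x,t}=p_t(x,\cdot)\mu$ such that $P_tu(x)=\int u\,d\nu_{x,t}$ is continuous in $x$ for bounded Borel $u$. The measure $d\nu_{x,t}(y)d\mu(x)$ is symmetric. Moreover:

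(a) $|\nabla P_tu|^2\leq\kappa(t)\left(P_t(u^2)-(P_tu)^2\right)$ almost everywhere.

(b) $(P_tu(x))^2\leq e^{\kappa(t)d(x,y)^2}P_t(u^2)(y)$ for all $x,y\in X$.

(c) If $u$ is also Lipschitz, then $e^{-Kt}(P_t|\nabla u|^2)^{1/2}$ is an upper gradient of $P_tu$.

(d) Call $u$ a test function if it is bounded and Lipschitz and $Lu\in W^{1,2}\cap L^\infty$. Test functions are dense in $W^{1,2}$, and $\langle\nabla u_1,\nabla u_2\rangle\in W^{1,2}\cap L^\infty$ for any two of them.
\end{theorem}

The inequalities (a) and (b) also hold on every complete weighted manifold with $Ric+\nabla^2f\geq Kg$, of finite or infinite measure \cite{BGL}.

Fix a countable family of test functions which is dense in $W^{1,2}$. Let $m(x)\in\{0,1,\dots,\infty\}$ be the supremum of the ranks of the Gram matrices $(\langle\nabla u_i,\nabla u_j\rangle(x))$ of its finite subfamilies. By density, the Gram matrix of any finite family in $W^{1,2}$ has rank at most $m$ almost everywhere. On an $n$-manifold we have $m\leq n$.

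In the next three lemmas we assume that $m\leq n$ almost everywhere, and we put $\bar m=\int m\,d\mu$.

\begin{lemma}\label{fisher}
Let $\{E_i\}$ be a finite Borel partition of $X$, and let $\rho_i=P_t1_{E_i}$, where null sets $E_i$ are discarded. Then almost everywhere, and for all real numbers $a_i$,
$$
\Big|\sum_ia_i\nabla\rho_i\Big|^2\leq\kappa(t)\sum_ia_i^2\rho_i,\qquad\quad
\sum_i\frac{|\nabla\rho_i|^2}{\rho_i}\leq\kappa(t)\,m.
$$
\end{lemma}

\noindent{\it Proof.} By (b), $\rho_i>0$. The first inequality follows from (a) for $u=\sum a_i1_{E_i}$ with rational $a_i$, and then by continuity in the $a_i$. It says that the eigenvalues of the matrix $\langle\nabla\rho_i,\nabla\rho_j\rangle/\sqrt{\rho_i\rho_j}$ are at most $\kappa(t)$. This matrix has rank at most $m$, so its trace is at most $\kappa(t)m$. \hfill$\square$
\medskip

The next lemma localizes the principle that the Fisher information controls the speed of the heat flow, cf. \cite{OV}. Write $d_R=\min(d,R)$.

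\begin{lemma}\label{dist}
For $0\leq w\in W^{1,2}\cap L^\infty$ and $R,t>0$,
$$
\left(\int w(x)\int d_R(x,y)^2d\nu_{x,t}(y)\,d\mu(x)\right)^{1/2}
\leq\sigma(t)\left(\int wm\,d\mu\right)^{1/2}+R\left(\sigma(t)\int|\nabla w|d\mu\right)^{1/2}.
$$
In particular,
\begin{equation}\label{mom}
\int\!\!\int d(x,y)^2d\nu_{x,t}(y)d\mu(x)\leq\bar m\,\sigma(t)^2.
\end{equation}
\end{lemma}

\noindent{\it Proof.} Take a partition as in Lemma \ref{fisher} and points $y_i\in E_i$. Put $h_i=d_R(\cdot,y_i)$ and $e(t)=\sum_i\int wh_i^2\rho_i\,d\mu$. Let $a=\int wm\,d\mu$ and $b=R^2\int|\nabla w|d\mu$. For $t>0$ we have
$$
e'=-\sum_i\int\langle\nabla\rho_i,\,2wh_i\nabla h_i+h_i^2\nabla w\rangle d\mu\leq\sqrt{\kappa}\,(2\sqrt{ae}+b).
$$
For the first term we used $|\nabla h_i|\leq1$, the Cauchy-Schwarz inequality and the second inequality of Lemma \ref{fisher}. For the second term we used the first inequality with $a_i=h_i^2$. Hence, for $s\leq t$,
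$$
e(s)\leq e(0)+b\sigma(t)+2\sqrt a\int_0^s\sqrt{e}\,d\sigma,
$$
which yields $\sqrt{e(t)}\leq\sqrt{e(0)+b\sigma(t)}+\sqrt a\,\sigma(t)$.

Now choose partitions for which the map sending $E_i$ to $y_i$ converges to the identity in $\mu$-measure. Then $e(0)\to0$, and $e(t)$ tends to the double integral in the statement. Finally, $(\ref{mom})$ is the case $w=1$, $R\to\infty$. \hfill$\square$
\medskip

We introduce the non-negative quantities
$$
S_t(x)=\int p_t(x,y)\log p_t(x,y)\,d\mu(y),\quad I(t)=\int S_t\,d\mu,\quad H(r)=\int\log\frac1{v(x,r)}\,d\mu(x).
$$

\begin{lemma}\label{ent}
Suppose that $\int\!\int d^2d\mu\,d\mu\leq Q<\infty$. There is $C=C(n,K,Q)$ such that, for $0<s\leq t\leq1$ and $0<r\leq R$,
\begin{eqnarray}
&&S_t(x)\leq\log\frac1{v(x,r_t)},\qquad 0\leq H(r_t)-I(t)\leq C,\label{SH}\\
&&I(s)-I(t)\leq\bar m\int_s^t\kappa,\label{II}\\
&&H(r)-H(R)\leq\bar m\log\frac Rr+C.\label{HH}
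\end{eqnarray}
Moreover $H(r)\leq Q/r^2$, and consequently
\begin{equation}\label{H1}
H(r)\leq\bar m\log\frac1r+C\qquad\hbox{for }0<r\leq1.
\end{equation}
\end{lemma}

\noindent{\it Proof.} Jensen's inequality gives $H(r)\leq Q/r^2$. Multiplying (b) by $e^{-\kappa(t)d(x,y)^2}$ and integrating in $y$, we get $v(x,r_t)(P_tu(x))^2\leq\int u^2d\mu$. By Jensen's inequality and duality,
$$
S_t(x)\leq\log\int p_t(x,y)^2d\mu(y)\leq\log\frac1{v(x,r_t)}.
$$
In the other direction we use the entropy inequality
\begin{equation}\label{gibbs}
S_t(x)\geq\int\psi\,d\nu_{x,t}-\log\int e^\psi d\mu
\end{equation}
with $\psi=-\kappa(t)d(x,\cdot)^2$. Together with $(\ref{mom})$ it gives $H(r_t)-I(t)\leq n\kappa(t)\sigma(t)^2\leq C$. This proves $(\ref{SH})$.

For a finite partition $\mathcal P=\{E_i\}$, let $I_{\mathcal P}(t)=\sum_i\int\rho_i\log(\rho_i/\mu(E_i))\,d\mu$. The entropy dissipation formula and Lemma \ref{fisher} give
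$$
-I_{\mathcal P}'(t)=\sum_i\int\frac{|\nabla\rho_i|^2}{\rho_i}\,d\mu\leq\bar m\kappa(t).
$$
Since $\rho_i(x)=\nu_{x,t}(E_i)$, the numbers $I_{\mathcal P}(t)$ increase to $I(t)$ along a refining sequence of partitions which generates the Borel sets. This proves $(\ref{II})$.

For $R\leq r_1$, the inequality $(\ref{HH})$ follows from $(\ref{intk})$, $(\ref{SH})$ and $(\ref{II})$. The remaining cases follow because $0\leq H\leq Q/r_1^2$ on $[r_1,\infty)$. Taking $R=1$ gives $(\ref{H1})$. \hfill$\square$
\medskip

For the rest of this section, let $(M,g,\mu)\in\M(n,K,D)$. If $D<\infty$, we may take $Q=D^2$. If $K>0$, then $\sigma(\infty)=\pi/(2\sqrt K)$, and letting $t\to\infty$ in $(\ref{mom})$ we may take
$$
Q=\frac{\pi^2n}{4K}.
$$
This form of Myers' theorem also follows from Bamler's concentration inequality \cite{Bam1}.

The next lemma is the main step towards $(\ref{hom})$. The commutator identity in its proof is the one used for flows of Sobolev vector fields in \cite{AT,BS}. Here we apply it to the logarithm of the heat kernel.

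\begin{lemma}\label{var}
For $0<t\leq1$ we have $\|P_tS_t-I(t)\|_{L^2(\mu)}\leq C(K,D)\sqrt n$.
\end{lemma}

\noindent{\it Proof.} Fix $y$ and a unit vector $e\in T_yM$. The function $u=\partial_e\log p_t(\cdot,y)$ satisfies $\partial_eP_tu(y)=\int u^2d\nu_{y,t}$. So (a) gives $\int u^2d\nu_{y,t}\leq\kappa(t)$. Summing over an orthonormal basis, we obtain
\begin{equation}\label{fis}
\int_M\frac{|\nabla_yp_t(x,y)|^2}{p_t(x,y)}\,d\mu(x)\leq n\kappa(t).
\end{equation}

Fix $t$. For $0\leq s\leq t$ put
$$
\phi_{x,s}=P_{t-s}\big(\log p_t(x,\cdot)\big),\qquad V_s(x,z)=\nabla\phi_{x,s}(z)\in T_zM.
$$
By (c) and $(\ref{fis})$,
\begin{equation}\label{V}
\int\!\!\int|V_s(x,z)|^2p_s(x,z)\,d\mu(x)d\mu(z)\leq e^{2|K|}n\kappa(t).
\end{equation}
Given $u\in C^\infty(M)$, define
$$
A(s)=\int\!\!\int\langle\nabla u(z),V_s(x,z)\rangle\,p_s(x,z)\,d\mu(z)d\mu(x).
$$
Since $\int\nabla_zp_t(x,z)d\mu(x)=0$, we have $A(t)=0$. For the same reason $V_0(x,x)=\nabla S_t(x)$. Thus
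$$
A(0+)=\int\langle\nabla u,\nabla S_t\rangle d\mu=-\int S_t\,Lu\,d\mu.
$$

Let ${\rm div}_f$ be the divergence with respect to $\mu$, and write $Ric_f=Ric+\nabla^2f$. For smooth $\phi$ we have
\begin{eqnarray*}
L\langle\nabla u,\nabla\phi\rangle-\langle\nabla u,\nabla L\phi\rangle
&=&\langle\nabla Lu,\nabla\phi\rangle+2\langle\nabla^2u,\nabla^2\phi\rangle+2Ric_f(\nabla u,\nabla\phi)\\
&=&2\,{\rm div}_f\big(\nabla^2u(\nabla\phi)\big)-\langle\nabla Lu,\nabla\phi\rangle.
\end{eqnarray*}
The first line is Bochner's formula, and the second uses ${\rm div}_f\nabla^2u=\nabla Lu+Ric_f(\nabla u)$. Integrating by parts in $z$, we find
$$
A'(s)=-\int\!\!\int\Big(2\nabla^2u(\nabla_zp_s,V_s)+\langle\nabla Lu,V_s\rangle p_s\Big)d\mu(x)d\mu(z).
$$
For fixed $z$, apply (a) to the components of $V_s(\cdot,z)$ in an orthonormal basis of $T_zM$. This gives
$$
\left|\int\nabla_zp_s(x,z)\otimes V_s(x,z)\,d\mu(x)\right|^2\leq\kappa(s)\int|V_s(x,z)|^2p_s(x,z)\,d\mu(x).
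$$
Using $(\ref{V})$ and integrating over $s\in(0,t)$, we conclude that
\begin{equation}\label{key}
\left|\int S_t\,Lu\,d\mu\right|\leq e^{|K|}\sqrt{n\kappa(t)}\,\Big(2\sigma(t)\|\nabla^2u\|_2+t\|\nabla Lu\|_2\Big).
\end{equation}

Now let $h=P_tS_t-I(t)$, which has mean zero, and solve $Lu=P_th$. The left side of $(\ref{key})$ is then $\|h\|_2^2$. By the spectral theorem, $\|\nabla Lu\|_2\leq\|h\|_2/\sqrt{2t}$. By Bochner's formula,
$$
\|\nabla^2u\|_2^2\leq\|Lu\|_2^2-K\|\nabla u\|_2^2\leq\left(1+\frac{\max(-K,0)}{\lambda_1}\right)\|h\|_2^2,
$$
where $\lambda_1$ is the first non-zero eigenvalue of $-L$.

It remains to bound $\lambda_1$ from below when $K<0$. By \cite{CW,BQ,AN}, see also \cite[Theorem 2.1]{FLL}, $\lambda_1$ is at least the first non-zero Neumann eigenvalue of $-\frac{d^2}{dx^2}+Kx\frac d{dx}$ on the centered interval of length ${\rm diam}(M)$. Comparing the weight $e^{-Kx^2/2}$ with a constant, we get $\lambda_1\geq\pi^2D^{-2}e^{-|K|D^2/8}$. Thus $(\ref{key})$ gives $\|h\|_2^2\leq C\sqrt n\|h\|_2$. \hfill$\square$
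\medskip

\noindent{\bf Proof of Theorem \ref{th1}.} The inequality $(\ref{bg})$ follows from $(\ref{HH})$. For $r\geq r_1$, the left side of $(\ref{hom})$ is at most $2H(r)\leq2Q/r_1^2$.

Otherwise $r=r_{2t}$ with $2t<1$. We have $\nu_{x,2t}=\int\nu_{y,t}\,d\nu_{x,t}(y)$, so $S_{2t}\leq P_tS_t$ by the convexity of the entropy. Therefore the two functions
$$
\log\frac1{v(\cdot,r)}-S_{2t}\qquad\hbox{and}\qquad P_tS_t-S_{2t}
$$
are non-negative. Their integrals are $H(r_{2t})-I(2t)$ and $I(t)-I(2t)$, which are bounded by Lemma \ref{ent}. Together with Lemma \ref{var}, this gives
$$
\int_M\left|\log\frac1{v(x,r)}-I(t)\right|d\mu(x)\leq C.
$$
Now $(\ref{hom})$ follows from the triangle inequality. \hfill$\square$

\section{Proof of Theorem \ref{th2}}

We need two lemmas about an $RCD(K,\infty)$ space $(X,d,\mu)$ as in Section 2. Let $k\geq1$, let $F=(F_1,\dots,F_k)$ consist of test functions, and let $\eta>0$. Put
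\begin{equation}\label{chart}
G=(\langle\nabla F_i,\nabla F_j\rangle),\qquad w=(\det G-\eta)_+,\qquad\Omega=\{w>0\}.
\end{equation}
We fix a bounded Borel representative of $G$. By Theorem \ref{facts}(d), $G$ and $w$ belong to $W^{1,2}\cap L^\infty$. The inverse $G^{-1}=(G^{ij})$ is bounded on $\Omega$. Countably many sets of the form $\Omega$ cover almost all of $\{m\geq k\}$.

\begin{lemma}\label{ac}
The measure $F_*(\mu|_\Omega)$ is absolutely continuous. For almost every $x\in\Omega$ there is $C_x<\infty$ such that $v(x,r)\leq C_xr^k$ for all $r>0$.
\end{lemma}

\noindent{\it Proof.} We use Malliavin's integration by parts. The function $wG^{ij}$, extended by zero, is a locally Lipschitz function of $G$. Hence it lies in $W^{1,2}\cap L^\infty$. For $\varphi\in C_0^\infty(\R^k)$,
\begin{eqnarray*}
\int(\partial_i\varphi)(F)\,w\,d\mu&=&\sum_j\int wG^{ij}\langle\nabla(\varphi\circ F),\nabla F_j\rangle d\mu\\
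&=&-\sum_j\int\varphi(F)\Big(\langle\nabla(wG^{ij}),\nabla F_j\rangle+wG^{ij}LF_j\Big)d\mu.
\end{eqnarray*}
Thus the distributional derivatives of $F_*(w\mu)$ are finite measures. So $F_*(w\mu)$ has a density of bounded variation, and the first assertion follows.

Let $N$ be the set where $\limsup_{r\to0}r^{-k}\mu(B(x,r))=\infty$. The $5r$-covering lemma gives $\mathcal H^k(N)=0$. Hence $F(N)$ is Lebesgue null, and $\mu(N\cap\Omega)=0$. For $x\notin N$ the ratio $r^{-k}\mu(B(x,r))$ is bounded on $(0,\infty)$. Integrating over the radii gives the second assertion. \hfill$\square$
\medskip

The idea of the next lemma is the following. By Lemma \ref{dist}, the mean square displacement of the diffusion in a short time $t$ is at most about $2kt$. The coordinates $F$ already account for this amount. So they must account for the whole distance.

\begin{lemma}\label{rect}
Suppose that $m=k$ almost everywhere. Then almost all of $\Omega$ is covered by countably many compact sets $A\subset\Omega$ on which $G$ is continuous and
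\begin{equation}\label{iso}
\frac{|G(x)^{-1/2}(F(y)-F(x))|}{d(x,y)}\longrightarrow1
\end{equation}
uniformly for distinct $x,y\in A$, as $d(x,y)\to0$.
\end{lemma}

\noindent{\it Proof.} In this proof $C$ may depend on $K$, $k$, $F$ and $\eta$, and $t\leq1$. For $x\in\Omega$ put
$$
u_x=G(x)^{-1/2}(F-F(x)),\qquad\theta_t(x)^2=\int|G(y)-G(x)|^2d\nu_{x,t}(y).
$$
The maps $u_x$, their Lipschitz constants and $Lu_x$ are bounded uniformly in $x$. By the spectral theorem,
\begin{equation}\label{theta}
\int\theta_t^2\,d\mu=2\int\langle G,G-P_tG\rangle d\mu\leq2t\int|\nabla G|^2d\mu\leq Ct.
\end{equation}
Consequently $\Theta=1+\sup_{j\geq0}2^{j/2}\theta_{4^{-j}}$ belongs to $L^2(\mu)$.
\medskip

{\it Step 1.} We claim that, for $x\in\Omega$ and $y\in X$ with $r=d(x,y)\leq1$,
\begin{equation}\label{up}
|u_x(y)|\leq r+C\Theta(x)r^{3/2}.
\end{equation}
Choose $s=4^{-j}$ with $r\leq\sqrt s<2r$. Let $e\in\R^k$ be a unit vector and $\phi=e\cdot u_x$. Then $|\nabla\phi|^2\leq1+C|G-G(x)|$. By (b),
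$$
P_s|\nabla\phi|^2\leq1+C\theta_s(x)\qquad\hbox{on }B(x,2r).
$$
Integrating (c) along almost minimizing curves, we get
$$
|P_s\phi(y)-P_s\phi(x)|\leq r(1+Cs+C\theta_s(x)).
$$
Moreover $|P_s\phi-\phi|\leq Cs$ and $\theta_s(x)\leq\Theta(x)\sqrt{2r}$. This proves $(\ref{up})$.
\medskip

{\it Step 2.} Let $R=t^{4/9}$ and
$$
\psi_t(x,y)=d_R(x,y)^2-\min(|u_x(y)|,R)^2.
$$
We claim that
\begin{equation}\label{rate}
\int w(x)\int|\psi_t(x,y)|\,d\nu_{x,t}(y)\,d\mu(x)\leq Ct^{10/9}.
\end{equation}
We have $u_x(x)=0$ and
$$
2k-C|G-G(x)|-C|u_x|\leq L|u_x|^2\leq C,\qquad L|u_x|^4\leq C|u_x|^2.
$$
The formula $P_t\phi-\phi=\int_0^tP_sL\phi\,ds$ therefore gives
\begin{equation}\label{u24}
\int|u_x|^2d\nu_{x,t}\leq Ct,\qquad\int|u_x|^4d\nu_{x,t}\leq Ct^2,
\end{equation}
and
$$
\int|u_x|^2d\nu_{x,t}\geq2kt-C\int_0^t\theta_s(x)ds-Ct^{3/2}.
$$
Note that $\min(a,R)^2\geq a^2-a^4/R^2$ for $a\geq 0$, and that $t^2/R^2=t^{10/9}$. Using $(\ref{theta})$, we obtain
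$$
\int w(x)\int\min(|u_x|,R)^2d\nu_{x,t}\,d\mu(x)\geq2kt\int w\,d\mu-Ct^{10/9}.
$$
On the other hand, $R\sigma(t)^{3/2}\leq Ct^{43/36}\leq Ct^{10/9}$. So Lemma \ref{dist} gives
$$
\int w(x)\int d_R(x,\cdot)^2d\nu_{x,t}\,d\mu(x)\leq2kt\int w\,d\mu+Ct^{10/9}.
$$
This proves $(\ref{rate})$ with $\psi_t$ in place of $|\psi_t|$. It remains to bound the negative part of $\psi_t$. If $d(x,y)\geq R$, then $\psi_t\geq0$. Otherwise $(\ref{up})$ gives
$$
-\psi_t\leq C\Theta(x)R^{5/2}=C\Theta(x)t^{10/9}.
$$
Since $\Theta$ is integrable, $(\ref{rate})$ follows.
\medskip

{\it Step 3.} From now on $t$ runs through the sequence $4^{-j}$. Since $\sum_j4^{-j/9}<\infty$, the estimate $(\ref{rate})$ implies that
\begin{equation}\label{ae}
\frac1t\int|\psi_t(x,\cdot)|\,d\nu_{x,t}\longrightarrow0
\end{equation}
for almost every $x\in\Omega$. By the theorems of Egorov and Lusin, almost all of $\Omega$ is covered by countably many compact sets $A$ on which $(\ref{ae})$ is uniform, $\Theta$ is bounded and $G$ is continuous. On such a set, the upper bound in $(\ref{iso})$ follows from $(\ref{up})$.

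For the lower bound, fix $\delta\in(0,1)$ and let $x,y\in A$ with $r=d(x,y)$ small. Choose $t$ with $\delta r\leq\sqrt t<2\delta r$. By $(\ref{u24})$ and $(\ref{ae})$ at the point $y$, we have $\int d_R(y,\cdot)^2d\nu_{y,t}\leq Ct$. Since $R/\sqrt t\to\infty$, there is a constant $C_1$, independent of $\delta$, such that
$$
\nu_{y,t}\big(B(y,C_1\sqrt t)\big)\geq\frac12.
$$
Let $Z=\{z:\psi_t(x,z)>t\}$. By (b), and by $(\ref{ae})$ at the point $x$,
$$
\nu_{y,t}(Z)^2\leq e^{C/\delta^2}\nu_{x,t}(Z)\longrightarrow0
$$
uniformly as $r\to0$. So for small $r$ there is a point $z\in B(y,C_1\sqrt t)\setminus Z$, and this point satisfies $d(x,z)<R$. Hence $d(x,z)^2\leq|u_x(z)|^2+t$. Since $u_x$ is $C$-Lipschitz, we conclude that
$$
r\leq|u_x(y)|+C\delta r.
$$
As $\delta$ is arbitrary, this proves $(\ref{iso})$. \hfill$\square$
\medskip

\noindent{\bf Proof of Theorem \ref{th2}.} We first prove precompactness. Let $(M,g,\mu)\in\M(n,K,D)$ and $\varepsilon>0$. We have $v(x,r)\leq\mu(B(x,\varepsilon))+e^{-\varepsilon^2/r^2}$. By $(\ref{H1})$ and Markov's inequality, for small $r$,
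$$
\mu\left\{x:\mu(B(x,\varepsilon))\leq e^{-\varepsilon^2/r^2}\right\}\leq\frac{n\log(1/r)+C}{\varepsilon^2/r^2-\log2}.
$$
Fix $r=r(\varepsilon,n,K,D)$ such that the right side is less than $\varepsilon$. Then a set of measure at least $1-\varepsilon$ is covered by at most $e^{\varepsilon^2/r^2}$ balls of radius $2\varepsilon$. Together with $\int\!\int d^2d\mu\,d\mu\leq Q$, this is Gromov's criterion for precompactness in the measured sense, see \cite[Section 7]{GPW}.

Let $(X,d,\mu)$ be the limit of a sequence $(M_j,g_j,\mu_j)$. It is an $RCD(K,\infty)$ space by the stability theorem of Gigli, Mondino and Savar\'e \cite{GMS}, and $\int\!\int d^2d\mu\,d\mu\leq Q$. For fixed $r$, the functions $v_j(\cdot,r)$ are defined on the whole ambient space. They are uniformly Lipschitz and converge pointwise to $v(\cdot,r)>0$. By Fatou's lemma for weakly convergent measures, $(\ref{hom})$ holds on $X$, and so does
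\begin{equation}\label{Hn}
H(r)\leq n\log\frac1r+C,\qquad0<r\leq1.
\end{equation}

We now show that $m$ is constant on $X$. Let $k\geq1$ be an integer with $\mu\{m\geq k\}>0$. By Lemma \ref{ac}, there are a set $E$ of positive measure and a constant $C_E$ such that $v(x,r)\leq C_Er^k$ for all $x\in E$ and $r>0$. Restricting the variable $x$ in $(\ref{hom})$ to $E$, we find
\begin{equation}\label{Hk}
H(r)\geq\frac1{\mu(E)}\int_E\log\frac1{v(x,r)}\,d\mu(x)-\frac C{\mu(E)}\geq k\log\frac1r-C',
\end{equation}
with $C'$ independent of $r$. Comparison with $(\ref{Hn})$ gives $k\leq n$. Thus $m\leq n$ almost everywhere, and Lemma \ref{ent} applies to $X$ itself.

Take for $k$ the essential supremum of $m$. If $k\geq1$, then $(\ref{Hk})$ and $(\ref{H1})$ give $k\leq\bar m=\int m\,d\mu$. Hence $m=k$ almost everywhere, and this is trivially true also when $k=0$.

If $k=0$, then $\nu_{x,t}=\delta_x$ for almost every $x$ by $(\ref{mom})$. These measures are mutually absolutely continuous by (b), so $X$ is a point. If $k\geq1$, cover almost all of $X$ by countably many sets $\Omega$ as in $(\ref{chart})$, and cover these by the sets $A$ of Lemma \ref{rect}. Cover each $A$ by finitely many compact pieces of sufficiently small diameter. On a piece containing a point $x_0$, the map $G(x_0)^{-1/2}F$ is $(1+\varepsilon)$-bi-Lipschitz, by $(\ref{iso})$ and the continuity of $G$. It pushes the restriction of $\mu$ forward to an absolutely continuous measure, by Lemma \ref{ac}. \hfill$\square$

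\section{The fundamental group}

In this section we prove Theorem \ref{th3} and Corollary \ref{cor}. As in the case of constant $f$ treated in \cite{BGT}, we combine a growth estimate with the following theorem.

\begin{theorem}\label{bgt}
(Breuillard-Green-Tao \cite[Section 11]{BGT}) For every $\Lambda\geq1$ there is an integer $N(\Lambda)$ with the following property. Let $\Gamma'$ be a group generated by a finite symmetric set $\Sigma$ which contains the identity. Suppose that $\Sigma^{N(\Lambda)}\subset B$ for a finite set $B\subset\Gamma'$ with $|B^2|\leq\Lambda|B|$. Then $\Gamma'$ has a subgroup, of index bounded in terms of $\Lambda$, which is nilpotent modulo a finite normal subgroup. In particular, $\Gamma'$ is virtually nilpotent.
\end{theorem}

Let $\tilde M$ be the universal cover of $M$, with the lifted metric and the lifted measure $\tilde\mu$. Let $\Gamma$ be its deck group, and fix $o\in\tilde M$.

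\begin{lemma}\label{growth}
Let $(M,g,\mu)\in\M(n,-\eta,D)$, where $0<\eta\leq1/(2n+8)$ and $1\leq D<\infty$. There are constants $R_1>2D$ and $C$, depending only on $n$ and $D$, such that the generating set $A=\{\gamma\in\Gamma:d(o,\gamma o)\leq R_1\}$ satisfies
$$
|A^l|\leq C\,l^ne^{C\eta l^2}|A|\qquad\hbox{for all integers }l\geq1.
$$
\end{lemma}

\noindent{\it Proof.} Let $\mathcal F\subset\bar B(o,D)$ be a fundamental domain, so that $\tilde\mu(\mathcal F)=1$. Let $\tilde p_t$ be the heat kernel of $\tilde M$. For a function $\Psi$ on $\tilde M\times\tilde M$ which is invariant under the diagonal action of $\Gamma$, write
$$
[\Psi]=\int_{\mathcal F}\int_{\tilde M}\Psi(x,y)\,d\tilde\mu(y)d\tilde\mu(x).
$$
Decomposing $\tilde M$ into the translates of $\mathcal F$, we see that $[\Psi]$ does not change when the two arguments of $\Psi$ are interchanged. The inequality $(\ref{fis})$ used only (a), so it holds on $\tilde M$. Hence
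$$
\big[\,|\nabla_y\tilde p_t|^2/\tilde p_t\,\big]\leq n\kappa(t),\qquad\hbox{where }\ \kappa(t)\leq\frac1{2t}+\eta.
$$
Put $\tilde I(t)=[\tilde p_t\log\tilde p_t]$ and $e(t)=[d^2\tilde p_t]$. Integration by parts in $y$ gives
\begin{equation}\label{cover}
\tilde I'\geq-n\kappa,\qquad e'\leq2\sqrt{n\kappa e},\qquad\hbox{and so}\quad e\leq n\sigma^2.
\end{equation}
These computations are justified by the Gaussian bounds for $\tilde p_t$ and its derivatives, which hold because $M$ is compact.

Let $V(R)=\tilde\mu(\bar B(o,R))$ and $Z=\int e^{-d(o,y)^2}d\tilde\mu(y)$. The number $Z$ is finite, since $V$ grows at most exponentially. By $(\ref{gibbs})$ with $\psi=-d(o,\cdot)^2$, and by $(\ref{cover})$,
$$
\tilde I(1)\geq-\log Z-2D^2-2n\sigma(1)^2\geq-\log Z-C.
$$
The first inequality in $(\ref{SH})$ used only (b), so it also holds on $\tilde M$. Let $R\geq D$. For $x\in\mathcal F$ we have $\bar B(o,R)\subset\bar B(x,2R)$, and therefore
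$$
\tilde I(R^2)\leq-\log V(R)+4R^2\kappa(R^2)\leq-\log V(R)+2+4\eta R^2.
$$
Finally, $(\ref{cover})$ gives $\tilde I(1)\leq\tilde I(R^2)+n\log R+n\eta R^2$. These three inequalities yield
\begin{equation}\label{VZ}
V(R)\leq CR^ne^{(n+4)\eta R^2}Z,\qquad R\geq D.
\end{equation}

Since $(n+4)\eta\leq1/2$, it follows from $(\ref{VZ})$ that there is an integer $R_0=R_0(n,D)\geq D$ such that
$$
Z\leq V(R_0)+\sum_{j\geq R_0}e^{-j^2}V(j+1)\leq V(R_0)+\frac Z2.
$$
Let $R_1=R_0+2D$. The translates $\gamma\mathcal F$, $\gamma\in A$, cover $\bar B(o,R_0)$. Thus $Z\leq2V(R_0)\leq2|A|$. Also $|A^l|\leq V(lR_1+D)$. The lemma now follows from $(\ref{VZ})$. \hfill$\square$
\medskip

\noindent{\bf Proof of Theorem \ref{th3}.} After multiplying the metric by a constant which depends only on $n$ and $K$, and increasing $D$, we are in the situation of Lemma \ref{growth}. Take $o$ above $p$. Then $|A^5|\leq\Lambda|A|$ with $\Lambda=\Lambda(n,K,D)$. Let $\varepsilon=R_1/N(\Lambda)$, let $\Sigma=\{\gamma:d(o,\gamma o)\leq\varepsilon\}$, and let $\Gamma'$ be the group generated by $\Sigma$. The set $B=A^2\cap\Gamma'$ contains $\Sigma^{N(\Lambda)}$.

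Suppose that $A$ meets exactly $q$ left cosets of $\Gamma'$. Since $A$ is symmetric,
$$
|A|\leq q\,|A^2\cap\Gamma'|,\qquad q\,|A^4\cap\Gamma'|\leq|A^5|.
$$
Hence $|B^2|\leq|A^4\cap\Gamma'|\leq\Lambda|B|$. By Theorem \ref{bgt}, $\Gamma'$ is virtually nilpotent. \hfill$\square$
\medskip

\noindent{\bf Proof of Corollary \ref{cor}.} Let $\varepsilon_0\leq1$ be a constant as in Theorem \ref{th3} for the class $\M(n,-1,1)$. Rescale $M$ to have diameter $\varepsilon_0/3$. If $\varepsilon(n)\leq\varepsilon_0^2/9$, the rescaled manifold belongs to this class. Its fundamental group is generated by loops of length at most $\varepsilon_0$, so it is virtually nilpotent.

For the Betti number, rescale $M$ to have diameter one, and apply Lemma \ref{growth} with $D=1$ and $\eta=\varepsilon(n)$. Suppose that there is a surjective homomorphism $\alpha:\Gamma\to\mathbb Z^b$ with $b=n+1$. Choose $\gamma_1,\dots,\gamma_b\in A$ which maximize $|\det(\alpha(\gamma_1),\dots,\alpha(\gamma_b))|$. By Cramer's rule, every element of $\alpha(A)$ has coordinates in $[-1,1]$ with respect to the basis $\alpha(\gamma_i)$. Therefore the sets
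$$
\gamma_1^{3a_1}\cdots\gamma_b^{3a_b}A,\qquad a_i\in\{0,\dots,l-1\},
$$
are pairwise disjoint. They lie in $A^{3bl}$, so $|A^{3bl}|\geq l^{n+1}|A|$. Lemma \ref{growth} then gives $l\leq Ce^{C\varepsilon(n)l^2}$ for all $l\geq1$, with $C=C(n)$. This is false if we first fix $l>3C$ and then take $\varepsilon(n)\leq1/(Cl^2)$. Hence $b_1(M)\leq n$. \hfill$\square$

\end{document}
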